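\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*,label=\textup{(\arabic*)}}
\setlist[itemize]{leftmargin=*}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\pd}{\partial}
\newcommand{\wun}{\mathbf{1}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\VV}{\mathsf{V}}
\newcommand{\UU}{\mathsf{U}}
\newcommand{\WW}{\mathsf{W}}
\newcommand{\Ve}{\mathsf{V}[e^{-1}]}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\QQ}{\mathcal{Q}}
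\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Existence and completeness of inverse quantum hamiltonian reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Inverse quantum hamiltonian reduction embeds a vertex operator algebra into the tensor product of a smaller vertex algebra with free fields.
Such embeddings have been found for many W-algebras and are expected to account for all of their irreducible weight modules.
Here, we show that both phenomena are general.
We prove that a simple, self-dual, finitely strongly generated vertex operator algebra of CFT type has an inverse reduction whenever a torus of currents acts nontrivially on its associated variety.
We also prove that each of its irreducible modules, weight or not, is then the socle of a unique standard module.
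Finally, we show that the algebra is cut out of its realisation by a sequence of derivations, the first of which is a screening operator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

A nonrational vertex operator algebra usually has far more irreducible modules than highest-weight theory can see.
For affine vertex operator algebras and W-algebras, the modules that govern modularity and fusion are the relaxed ones and their spectral flows.
These are often called the standard modules \cite{CR}.

The most effective way to construct them goes back to Semikhatov \cite{Sem} and Adamovi\'c \cite{Ada}.
One embeds the algebra $\VV$ of interest into $\Pi\otimes\WW$, where $\Pi$ is the half-lattice vertex algebra and $\WW$ is a quantum hamiltonian reduction of $\VV$.
Standard modules are then obtained by restricting $(\Pi\otimes\WW)$-modules.
This procedure is known as inverse quantum hamiltonian reduction, or inverse reduction for short; see \cite{FFR} for a recent account.

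Two questions decide how far it can be taken.
The first is \emph{existence}: which vertex operator algebras have an inverse reduction?
The second is \emph{completeness}: does every irreducible $\VV$-module appear in a standard module?

\subsection{The state of the art}

Existence has so far been established one family at a time.
The original $\mathfrak{sl}_2$ construction was extended to the Bershadsky--Polyakov algebras in \cite{AKR1}, to $\mathfrak{sl}_3$ in \cite{ACG} and to subregular and hook-type W-algebras in \cite{Feh1,Feh2}.
Butson and Nair \cite{BN} have since treated all W-algebras of type A at generic level.
These proofs use explicit formulae, Wakimoto realisations or the geometry of Slodowy slices.
Physics suggests a wider scope: Beem, Meneghelli and Rastelli \cite{BMR} proposed that the vertex algebras of four-dimensional theories have similar realisations, dictated by their associated varieties.

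Less is known about completeness.
For $\mathfrak{sl}_2$, it was checked in \cite{Ada} against an existing classification.
Adamovi\'c, Kawasetsu and Ridout \cite{AKR2} gave an intrinsic proof for Bershadsky--Polyakov weight modules with finite-dimensional weight spaces.
They also put forward the thesis that inverse reduction is complete for affine vertex operator algebras and W-algebras in general.
Their argument depends on the structure of a particular Zhu algebra and on the explicit form of the embedding, and they ask whether the latter can be avoided.

Our main tool is localisation.
For nonnegatively graded vertex algebras and positive-energy modules, this was developed in \cite{MSV,Bor}.
In that setting, Arakawa, Dai and Song \cite{ADS} recently proved that two localisations related by a Fourier transform jointly detect modules.
Here, we have only one localisation and the modules carry no grading.

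\subsection{Results}

We shall say that a vertex operator algebra $\VV$ has \emph{strong CFT type} if it is finitely strongly generated and
\begin{equation}
\VV=\bigoplus_{n\in\frac12\ZZ_{\ge0}}\VV_n,\qquad \VV_0=\CC\wun,\qquad L_1\VV_1=0.
\end{equation}
For simple $\VV$, the last condition is self-duality \cite{Li94}.
All noncritical affine vertex operator algebras and W-algebras of simple Lie algebras are examples, whether universal or simple.
We write $X_\VV$ for the associated variety.
Our first main result, Theorem~\ref{thm:exist}, concerns existence.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} Let $\VV$ be simple of strong CFT type and suppose that an $r$-dimensional torus of currents, $r\ge1$, acts faithfully on $X_\VV$.
Then, there is a field $e\in\VV$ such that
\begin{equation}
\VV\subset\Ve\cong(\Pi^{\otimes r}\otimes\WW)^{\Gamma}.
\end{equation}
Here, $\Gamma$ is a finite abelian group and $\WW$ is a simple vertex algebra with $\dim X_\WW\le\dim X_\VV-2r$.
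\end{enumerate}
In particular, $\WW$ is $C_2$-cofinite if $\dim X_\VV=2r$, as anticipated in \cite{BMR}.

The localisation $\Ve$ is defined for any field $e$ that commutes with itself and whose annihilation modes are locally nilpotent.
We call such fields \emph{localisable} and refer to the irreducible $\Ve$-modules as \emph{standard}.
Our second main result, Theorem~\ref{thm:complete}, concerns completeness.
\begin{enumerate}[resume*]
\item\label{M2} Let $\VV$ have strong CFT type and let $e$ be homogeneous and localisable.
Every irreducible $\VV$-module is the socle of a unique standard module if and only if $e$ is not nilpotent in the simple quotient of $\VV$.
\end{enumerate}
Thus, an inverse reduction given by localisation is complete exactly when it descends to the simple quotient.
This always happens in \ref{M1}.
Since no condition is imposed on the module, Whittaker modules and modules with infinite-dimensional weight spaces are included.
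The proof uses neither Zhu algebras nor formulae for the embedding.

Applying the same ideas to $\Ve/\VV$ gives our third main result, Theorem~\ref{thm:screen}.
\begin{enumerate}[resume*]
\item\label{M3} In \ref{M1}, $\VV$ is the intersection of a descending chain of vertex subalgebras that starts from $\Ve$.
Each is the kernel of a derivation from its predecessor to a $\Ve$-module and the first nonzero derivation is a screening operator.
\end{enumerate}

There are two things that we do not prove.
We do not determine which standard modules have nonzero socles, so \ref{M2} gives an injection on isomorphism classes that we do not claim to be bijective.
We also only construct a conformal vector for $\WW$ under an extra hypothesis (Remark~\ref{rem:conf}).

\subsection{Outline}

Section~\ref{sec:loc} develops localisation for ungraded modules.
In Section~\ref{sec:class}, we prove \ref{M2} by bounding the order of vanishing of $e(z)^n$ linearly in $n$, and then deduce \ref{M3}.
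Section~\ref{sec:exist} proves \ref{M1}, the main step being a Darboux theorem that makes a set of extremal fields commute.
We conclude in Section~\ref{sec:ex} by specialising to weight modules and to W-algebras.

\section{Localising vertex algebras and modules}\label{sec:loc}

Throughout, vertex algebras are complex and purely even, while ``module'' means weak module.
We write $v(z)=\sum_n v_{(n)}z^{-n-1}$ and $\pd^{(n)}=\pd^n/n!$.
Recall that the submodule generated by a vector $m$ is spanned by the $v_{(n)}m$ \cite[Sec.~4.5]{LL}.
In this section, $\VV$ is an arbitrary vertex algebra.

\subsection{The winding filtration}

\begin{definition}
\leavevmode
\begin{itemize}
\item A field $e\in\VV$ is localisable if, for all $n\ge0$, $e_{(n)}e=0$ and $e_{(n)}$ acts locally nilpotently on $\VV$.
We then write $e(z)=\sum_{j\in\ZZ}e_jz^j$ and $e^n=e_0^n\wun$.
It is nilpotent if $e^n=0$ for some $n$.
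\item Given a $\VV$-module $\MM$ and $\ell\in\ZZ$, let $\MM^{\ge\ell}$ be the set of vectors on which each $e_j$, with $j<\ell$, acts nilpotently.
\end{itemize}
\end{definition}

The $e_j$ commute and the field of $e^n$ is $e(z)^n$.
Moreover, $[e_j,v(z)]$ is a combination of the $(e_{(n)}v)(z)$, $n\ge0$, with coefficients in $\CC[z^{\pm1}]$.
Hence, $\ad e_j$ acts nilpotently on each $v(z)$ and the $\MM^{\ge\ell}$ are submodules.
They form a decreasing filtration whose union is $\MM$.
By definition, $\VV=\VV^{\ge0}$.

\begin{lemma}\label{lem:order}
A vector $m$ lies in $\MM^{\ge\ell}$ if and only if there is an integer $K\ge0$ such that $e(z)^nm\in z^{\ell n-K}\MM[[z]]$ for all $n\ge0$.
\end{lemma}
\begin{proof}
Regard $e(z)$ as a Laurent series over the quotient of $\CC[e_j:j\in\ZZ]$ by the annihilator of $m$.
If $m\in\MM^{\ge\ell}$, then the sum of the terms of degree less than $\ell$ is nilpotent and the binomial theorem gives the estimate.
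Conversely, suppose that $e_j$ is the first coefficient that is not nilpotent.
Reducing modulo the nilradical shows that the coefficient of $z^{jn}$ in $e(z)^n$ is nonzero.
The estimate then gives $jn\ge\ell n-K$ for all $n$, so $j\ge\ell$.
\end{proof}

\subsection{Inverting a field}

We shall need a standard description of the units $f=\sum_jf_jz^j$ of $B((z))$, where $B$ is a commutative $\CC$-algebra.
The orders of $f$ and $f^{-1}$ at the primes of $B$ are upper semicontinuous and sum to $0$, so they are locally constant.
Thus, $B$ is a finite product of algebras $B_\ell$ in which $f_\ell$ is a unit and the $f_j$, $j<\ell$, are nilpotent.
Over $B_\ell$, the logarithm of $z^{-\ell}f_\ell^{-1}f$ converges, hence $\Res_z f^{-1}\pd_zf=\ell$.

Suppose then that a commutative vertex subalgebra contains $e$ and an inverse $e^{-1}$.
Set $c=e^{-1}\pd e$.
It follows that $c_{(0)}$ is diagonalisable on every module, with integer eigenvalues.
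On the eigenspace of eigenvalue $\ell$, $e_\ell$ is bijective and the $e_j$ with $j<\ell$ are locally nilpotent.
If $c_{(0)}$ acts as $\ell$, we say that the module has \emph{winding number} $\ell$.

\begin{proposition}\label{prop:loc}
Let $e\in\VV$ be localisable.
\begin{enumerate}
\item $\Ve=\VV[e_0^{-1}]$ is a vertex algebra and $\VV\to\Ve$ is a homomorphism.
It is generated by the image of $\VV$ and an inverse $e^{-1}$ that commutes with $e$ and with itself.
\item If $\MM=\MM^{\ge\ell}$, then $\MM[e_\ell^{-1}]$ is a $\Ve$-module of winding number $\ell$.
\item\label{it:ff} Every $\Ve$-module is a direct sum of submodules that have winding numbers.
A $\VV$-linear map between $\Ve$-modules of the same winding number is $\Ve$-linear.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\MM=\MM^{\ge\ell}$, $x=e_\ell$ and $\NN=\MM[x^{-1}]$.
As $\ad x$ is locally nilpotent on the Lie algebra of modes, the powers of $x$ form an Ore set in its enveloping algebra.
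The modes therefore act on $\NN$ and satisfy
\begin{equation}\label{eq:conj}
x^{-n}v(z)x^n=\sum_{i\ge0}\binom ni x^{-i}(-\ad x)^iv(z),\qquad n\in\ZZ,
\end{equation}
with a bound on $i$ that is independent of $n$.
In particular, each $v(z)$ is a field on $\NN$.

We now interpolate in $n$, following Mathieu \cite{Mat}.
Conjugate the Borcherds identity by $x^n$ and apply it to a vector in the image of $\MM$.
Both sides are polynomial in $n$, by \eqref{eq:conj}, and they agree for $n\ge0$.
They thus agree for all $n$, so $\NN$ is a $\VV$-module.

Next, put $g(z)=z^{-\ell}x^{-1}e(z)$.
For $m\in\NN$, the series $(g(z)-1)^im$ tend to $0$ in the $z$-adic topology.
Hence, $g(z)^n=\sum_i\binom ni(g(z)-1)^i$ is a field for every $n\in\ZZ$ and each coefficient of $g(z)^nm$ is polynomial in $n$.
This defines $e(z)^{-1}$.
By Lemma~\ref{lem:order}, applied to $v\in\VV=\VV^{\ge0}$, there is a $K$ such that $(z-w)^K[e(z)^n,v(w)]=0$ for all $n\ge0$.
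Equivalently,
\begin{equation}
(z-w)^K\bigl(g(z)^nv(w)-x^{-n}v(w)x^ng(z)^n\bigr)m=0.
\end{equation}
Each coefficient is polynomial in $n$, so we may take $n=-1$.
Thus, $e(z)^{-1}$ is local with every $v(w)$.

By \cite{Li96}, these fields generate a vertex algebra $\mathsf{F}_\NN$ for which $\NN$ is a module.
Since $c_{(0)}$ acts on $\NN$ as the scalar $\ell$, it acts as $0$ on $\mathsf{F}_\NN$.
Consequently, $e_0$ is bijective on $\mathsf{F}_\NN$ and $\VV\to\mathsf{F}_\NN$ extends to a $\VV$-linear map $\phi_\NN\colon\VV[e_0^{-1}]\to\mathsf{F}_\NN$.
This map intertwines the actions of $e(z)^{-1}$, because both are given by the same series in $e_0^{-1}$ and the $e_j$.
It is therefore surjective.

When $\NN=\VV[e_0^{-1}]$, the generating fields act regularly on $\wun$ and $f\mapsto f(z)\wun|_{z=0}$ is a left inverse of $\phi_\NN$.
This identifies $\VV[e_0^{-1}]$ with a vertex algebra, proving (1).
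For general $\NN$, $\phi_\NN$ preserves the vacuum and intertwines the generating fields, so it is a homomorphism.
This proves (2).
For (3), $c_{(0)}$ vanishes on $\Ve$ and so commutes with all modes.
Finally, the action of $\VV$ and the winding number determine that of $e(z)^{-1}$.
\end{proof}

Every nonzero ideal of $\Ve$ meets the image of $\VV$.
So if $\VV$ is simple and $e$ is not nilpotent, then $\VV\subset\Ve$ and $\Ve$ is simple too.

\section{Classifying irreducible modules}\label{sec:class}

In this section, $\VV$ has strong CFT type but need not be simple, and $e\in\VV_h$ is localisable with $h>0$.
Localisation can only fail to see a module if all of the $e_j$ act locally nilpotently on it.
Our task is to rule this out.

\subsection{Two estimates}

The first estimate says that a vector may be contracted to the vacuum without using fields of larger weight.

\begin{lemma}\label{lem:dual}
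If $u\in\VV_n$ is not in the maximal ideal, then there exist $p\le n$ and $v\in\VV_p$ such that $v_{(p+n-1)}u=\wun$.
\end{lemma}
\begin{proof}
The submodule generated by $u$ is an ideal, so it contains $\wun$.
Because $\VV_0=\CC\wun$ and $L_1\VV_1=0$, $\VV$ is spanned by derivatives of quasiprimary vectors.
There is thus a quasiprimary $v\in\VV_p$, for some $p$, with $v_{(p+n-1)}u=\wun$.
Let $\pi$ be the projection onto $\VV_0$.
Since $\pi L_1=0$, we have
\begin{equation}
(2p-2-k)\,\pi v_{(k+1)}=\pi[L_1,v_{(k)}]=-\pi v_{(k)}L_1.
\end{equation}
As $\pi v_{(k)}=0$ for $k\ll0$, induction shows that this holds for all $k\le2p-2$.
Hence, $p+n-1\ge2p-1$.
\end{proof}

The second says that pole orders grow at most linearly with the weight.

\begin{lemma}\label{lem:pole}
For each vector $m$ of a $\VV$-module $\MM$, there is a $C>0$ such that $v(z)m\in z^{-Cp}\MM[[z]]$ for all $p$ and all $v\in\VV_p$.
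\end{lemma}
\begin{proof}
Choose an even integer $C\ge2$ that works for a finite set of homogeneous strong generators.
Define the excess of $v_{(n)}$, $v\in\VV_p$, to be $n+1-Cp$.
We prove that a product of modes with positive total excess kills $m$, by induction on the sum of the weights of the fields involved.

Expand the modes in terms of those of the generators, using $(\pd v)_{(n)}=-nv_{(n-1)}$ and the definition of normal ordering.
This does not lower the total excess, nor does it raise the total weight.
We may therefore assume that all the modes belong to generators.
One of them has positive excess and so kills $m$.
Commute it to the right.
Each resulting term replaces a pair $u_{(n)}v_{(n')}$ by some $(u_{(j)}v)_{(n+n'-j)}$ with $j\ge0$.
This lowers the total weight by $j+1$ and raises the total excess by $(C-1)(j+1)$, so these terms kill $m$ by induction.
\end{proof}

\subsection{Completeness}

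We now compare these estimates with Lemma~\ref{lem:order}.
(A contraction to the vacuum also plays a key role in the faithfulness theorem of \cite{ADS}.)

\begin{proposition}\label{prop:null}
Suppose that $e$ is not nilpotent in the simple quotient of $\VV$.
Then, $\bigcap_\ell\MM^{\ge\ell}=0$ for every $\VV$-module $\MM$.
\end{proposition}
\begin{proof}
Let $m\in\MM^{\ge\ell}$ be nonzero.
Take $K$ as in Lemma~\ref{lem:order} and $C$ as in Lemma~\ref{lem:pole}.
As $C$ depends only on $m$, it suffices to show that $\ell\le Ch$.

For $n\ge1$, Lemma~\ref{lem:dual} provides $v\in\VV_p$, with $p\le hn$, such that $v_{(k)}e^n=\wun$ for $k=p+hn-1$.
The $v_{(j)}e^n$ with $j>k$ have negative weights and so vanish.
Locality therefore gives
\begin{equation}
F(z,w)=(z-w)^{k+1}v(z)e(w)^nm=(z-w)^{k+1}e(w)^nv(z)m.
\end{equation}
The first expression bounds the powers of $w$ below and the second does the same for $z$:
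\begin{equation}
F(z,w)\in z^{-Chn}w^{\ell n-K}\MM[[z,w]].
\end{equation}
On the other hand, $F(w,w)=(v_{(k)}e^n)(w)m=m$ is a nonzero constant.
Hence, $\ell n-K-Chn\le0$ for all $n\ge1$ and so $\ell\le Ch$.
\end{proof}

\begin{theorem}\label{thm:complete}
The following conditions are equivalent:
\begin{enumerate}
\item $e$ is not nilpotent in the simple quotient of $\VV$.
\item Every irreducible $\VV$-module is the $\VV$-socle of an irreducible $\Ve$-module, unique up to isomorphism.
\end{enumerate}
When they hold, every $\VV$-module has an exhaustive separated filtration whose successive quotients embed in $\Ve$-modules.
\end{theorem}
\begin{proof}
Assume (1).
The filtration is $\MM^{\ge\ell}$, because $\MM^{\ge\ell+1}$ is the kernel of $\MM^{\ge\ell}\to\MM^{\ge\ell}[e_\ell^{-1}]$.
If $\MM$ is irreducible, then Proposition~\ref{prop:null} gives a unique $\ell$ with $\MM^{\ge\ell}=\MM$ and $\MM^{\ge\ell+1}=0$.
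Thus, $\MM$ embeds in $\NN=\MM[e_\ell^{-1}]$.

Every nonzero $\VV$-submodule of $\NN$ meets $\MM$, hence contains it, so $\MM$ is the socle.
A nonzero $\Ve$-submodule is moreover stable under $e_\ell^{-1}$, so $\NN$ is irreducible.
If $\MM$ embeds in another irreducible $\Ve$-module $\NN'$, then the winding number of $\NN'$ must be $\ell$.
The embedding then extends to a nonzero $\VV$-linear map $\NN\to\NN'$, which is an isomorphism of $\Ve$-modules by Proposition~\ref{prop:loc}\ref{it:ff}.
This proves (2).

Conversely, (2) embeds the simple quotient of $\VV$ in a module on which $e(z)$ is invertible.
No power of $e$ can then vanish in this quotient.
\end{proof}

\subsection{Screening operators}

Suppose now that $\VV\to\Ve$ is injective.
The operator $L_{-1}$ is also the translation operator of $\Ve$, because their difference vanishes on $\VV$ and commutes with $e_0$.
If $\NN$ is a $\Ve$-module and $\zeta\in\NN$, then $\zeta(z)v=\ee^{zL_{-1}}v(-z)\zeta$ defines an intertwining operator \cite{FHL}.
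Its residue $\oint\zeta\colon\Ve\to\NN$ is called a \emph{screening operator}.
More generally, a linear map $S$ from a vertex subalgebra to $\NN$ is a \emph{derivation} if
\begin{equation}\label{eq:der}
S\bigl(u(z)v\bigr)=u(z)Sv+(Su)(z)v.
\end{equation}

The $\VV$-module $\QQ=\Ve/\VV$ satisfies $\QQ=\QQ^{\ge1}$.
For $\ell\ge1$, let $\VV^{(\ell)}\subseteq\Ve$ be the preimage of $\QQ^{\ge\ell}$ and consider the natural $\VV$-linear map
\begin{equation}
S_\ell\colon\VV^{(\ell)}\longrightarrow\NN_\ell=\QQ^{\ge\ell}[e_\ell^{-1}].
\end{equation}
Then, $\VV^{(1)}=\Ve$ and $\VV^{(\ell+1)}=\ker S_\ell$.

\begin{theorem}\label{thm:screen}
\leavevmode
\begin{enumerate}
\item Each $\VV^{(\ell)}$ is a vertex subalgebra and each $S_\ell$ is a derivation.
\item The first nonzero $S_\ell$ is a screening operator.
\item If $e$ is not nilpotent in the simple quotient of $\VV$, then $\VV=\bigcap_\ell\VV^{(\ell)}$.
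\end{enumerate}
\end{theorem}
\begin{proof}
The kernel of a derivation is a subalgebra.
For (1), we may thus assume inductively that $\VV^{(\ell)}$ is a subalgebra and prove that $S=S_\ell$ is a derivation.
Let $D(u,z)v$ be the difference of the two sides of \eqref{eq:der}.
Each of its three terms is an intertwining operator of $\VV$-modules.
Moreover, $D(u,z)v$ vanishes if $u\in\VV$ and, by skew-symmetry, if $v\in\VV$.
We may therefore regard $u$ and $v$ as elements of $\QQ^{\ge\ell}$.

Suppose that $D(u,z)v\ne0$ and let $m\in\NN_\ell$ be its lowest nonzero coefficient.
Choose a $K$ in Lemma~\ref{lem:order} that works for both $u$ and $v$ and put $s=\ell n-K$.
Since $(e^n)_{(i)}u=0$ for $i\ge-s$, the Jacobi identity gives
\begin{equation}
(w-z)^{-s}e(w)^nD(u,z)v=(-z+w)^{-s}D(u,z)e(w)^nv,
\end{equation}
each binomial being expanded in nonnegative powers of its second summand.
Only powers $w^j$ with $j\ge s$ occur on the right.
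On the left, the coefficient of the lowest possible power of $z$ is $w^{-s}e(w)^nm$.
Hence, $e(w)^nm\in w^{2\ell n-2K}\NN_\ell[[w]]$ for all $n$, so $m\in\NN_\ell^{\ge2\ell}$.
But $2\ell>\ell$ and $e_\ell$ is bijective on $\NN_\ell$, so $m=0$.
This contradiction proves (1).

The first nonzero $S_\ell$ is defined on all of $\Ve$.
Put $u=c$ in \eqref{eq:der} and take residues.
As $c_{(0)}$ is $0$ on $\Ve$ and $\ell$ on $\NN_\ell$, we get $S_\ell=\oint\zeta$ with $\zeta=-S_\ell(c)/\ell$.
This proves (2), while (3) is Proposition~\ref{prop:null} applied to $\QQ$.
\end{proof}

\begin{corollary}\label{cor:one}
$\VV$ is the kernel of a single screening operator on $\Ve$ in either of the following cases:
\begin{enumerate}
\item $\VV$ is freely generated and $e$ is one of its free generators.
\item $\VV$ is simple and $\QQ$ is irreducible.
\end{enumerate}
\end{corollary}
\begin{proof}
In the first case, $e_0$ and $e_1$ act on the associated graded algebra of $\VV$ as multiplication by distinct polynomial variables.
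So $e_1$ is injective on $\VV/e_0\VV$, hence on $\QQ$, and $\QQ^{\ge2}=0$.
In the second, Proposition~\ref{prop:null} shows that the filtration of $\QQ$ has exactly one jump.
\end{proof}

\section{Constructing inverse reductions}\label{sec:exist}

We turn to existence.
Neither self-duality nor a conformal vector is needed here.
It is enough that $\VV$ be \emph{lower bounded}, by which we mean graded by weights in $\frac1N\ZZ$, for some $N$, that are bounded below.

\subsection{Statement}

Let $R_\VV=\VV/C_2(\VV)$ be the $C_2$-algebra, so that $X_\VV$ is its reduced spectrum, and write $\bar u$ for the class of $u\in\VV$.
We use the following facts about Li's decreasing filtration $F^p\VV$ \cite{Li05}.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} $\gr\VV$ is a commutative differential algebra, generated by $R_\VV=F^0\VV/F^1\VV$.
The mode $u_{(-1)}$ acts on it as multiplication by $\bar u$, while the $u_{(-n)}$ with $n\ge2$ map $F^p\VV$ into $F^{p+1}\VV$.
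\item\label{L2} For each $n\ge2$, $F^p\VV$ lies in the span of the $u_{(-n)}v$ when $p\gg0$.
So if $\VV$ is lower bounded, then the lowest weight of $F^p\VV$ tends to infinity with $p$.
\end{enumerate}
Recall also that the half-lattice vertex algebra $\Pi$ \cite{BDT} is generated by Heisenberg fields $c$ and $d$, with $d_{(1)}c=\wun$ and $c_{(1)}c=d_{(1)}d=0$, together with the vertex operators $\ee^{nc}$, $n\in\ZZ$.

\begin{definition}
A torus of currents is a finite-dimensional subspace $\hh\subseteq\VV_1$ such that:
\begin{itemize}
\item $J_{(n)}J'\in\delta_{n,1}\CC\wun$ for all $J,J'\in\hh$ and $n\ge0$.
\item The $J_{(0)}$ are simultaneously diagonalisable on $\VV$ and their eigenvalues, the charges, generate a lattice $\Lambda\subset\hh^*$ with $\Lambda\otimes_\ZZ\CC\cong\hh^*$.
\end{itemize}
It acts faithfully on $X_\VV$ if the charges of the nonnilpotent homogeneous elements of $R_\VV$ span $\hh^*$.
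\end{definition}

\begin{theorem}\label{thm:exist}
Let $\VV$ be a simple lower-bounded vertex algebra with $R_\VV$ finitely generated.
Let $\hh$ be a torus of currents, of dimension $r\ge1$, that acts faithfully on $X_\VV$.
Then, there is a homogeneous, localisable, nonnilpotent $e\in\VV$, primary for $\hh$, and an isomorphism
\begin{equation}\label{eq:main}
\Ve\cong(\Pi^{\otimes r}\otimes\WW)^\Gamma
\end{equation}
that maps $\hh$ into the span of the Heisenberg fields of $\Pi^{\otimes r}$.
Here, $\WW$ is a simple lower-bounded vertex algebra with $R_\WW$ finitely generated and $\dim X_\WW\le\dim X_\VV-2r$.
The group $\Gamma$ is finite and abelian and acts on $\Pi^{\otimes r}$ by rescaling the vertex operators.
\end{theorem}

The proof occupies the rest of this section.

\subsection{Extremal fields}

Choose finitely many generators of $R_\VV$ that are homogeneous for both charge and weight.
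Let $(q_i,h_i)$ be the charges and weights of those that are not nilpotent.
Elements of negative weight are nilpotent, so $h_i\ge0$.
The polyhedron of real $\xi\in\hh$ satisfying $q_i(\xi)\le h_i$, for all $i$, therefore contains $0$.
It contains no line, because the $q_i$ span $\hh^*$, so it has a (rational) vertex $\xi$.

We regrade $\VV$ by giving weight $h-q(\xi)$ to a vector of charge $q$ and old weight $h$.
\emph{Until the end of the proof, weights refer to this new grading.}
The nonnilpotent generators now have nonnegative weights.
Moreover, $r$ of them have weight $0$ and linearly independent charges $q^1,\dots,q^r$.
Lift these to homogeneous $a^1,\dots,a^r\in\VV_0$ and put $a=a^1_{(-1)}\cdots a^r_{(-1)}\wun$.

\begin{lemma}\label{lem:extremal}
The new weights are bounded below and $\bar a$ is not nilpotent.
\end{lemma}
\begin{proof}
The weights of $R_\VV$ are bounded below, by $-\mu$ say, because its generators of negative weight are nilpotent.
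As in \cite{GN,Li05}, $\gr\VV$ is spanned by the products $\pd^{n_1}b_1\cdots\pd^{n_k}b_k$ with $b_i\in R_\VV$ and $n_1>\dots>n_k\ge0$.
(Indeed, expanding $\pd^{2n}(bb')$ rewrites $\pd^nb\,\pd^nb'$ using fewer factors or a larger $\sum_in_i^2$, keeping $\sum_in_i$ fixed.)
Such a product has weight at least $\binom k2-k\mu$, which is bounded below in $k$.
The same bound holds for $\VV$, by \ref{L2} for the old grading.

If $b\in\VV_0$, then the $b_{(n)}$ with $n\ge0$ lower weights.
Hence, $\ad b_{(-1)}$ is nilpotent on each field and on $\pd$, so the $b_{(-1)}$-torsion of $\VV$ is an ideal.
For $b=a^i$, this ideal does not contain $\wun$ and therefore vanishes.
Thus, $a^1_{(-1)}\cdots a^r_{(-1)}$ is injective.
If $\bar a$ were nilpotent, then this operator would be nilpotent on $\VV_0$, by \ref{L1} and \ref{L2}.
\end{proof}

Negative weights may occur, so the $a^i$ need not be localisable.
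We can nevertheless invert $x=a_{(-1)}$.

\begin{lemma}\label{lem:U}
$\UU=\VV[x^{-1}]$ is a simple lower-bounded vertex algebra containing $\VV$.
Moreover, $R_\UU$ is generated by the image of $R_\VV$ and an inverse of $\bar a$.
\end{lemma}
\begin{proof}
For a bilinear map $B$ between weight spaces, set $\delta_1B(u,v)=B(xu,v)-xB(u,v)$ and $\delta_2B(u,v)=B(u,xv)-xB(u,v)$.
Call $B$ bidifferential if $\delta_1$ and $\delta_2$ act nilpotently on it.
For $B(u,v)=u_{(n)}v$, we have
\begin{equation}
\begin{aligned}
\delta_1B(u,v)&=\sum_{j\ge1}a_{(-1-j)}u_{(n+j)}v+\sum_{j\ge0}u_{(n-1-j)}a_{(j)}v,\\
\delta_2B(u,v)&=-\sum_{j\ge0}(-1)^j(a_{(j)}u)_{(n-1-j)}v.
\end{aligned}
\end{equation}
These sums are finite and the modes of $a$ are differential operators of $\CC[x]$-modules.
In each term, the remaining product has a smaller sum of input and output weights than $B$.
By induction on this sum, every $B$ is bidifferential.
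It thus extends to $\UU$ by
\begin{equation}
B(x^ku,x^lv)=\sum_{i,j\ge0}\binom ki\binom lj x^{k+l-i-j}\delta_1^i\delta_2^jB(u,v),\qquad k,l\in\ZZ.
\end{equation}
On fixed weight spaces, the vertex algebra axioms are identities between polydifferential operators, so they extend to $\UU$ too.

As $\bar a$ is not nilpotent, $\VV\to\UU$ is nonzero, hence injective.
A nonzero ideal of $\UU$ meets $\VV$, so $\UU$ is simple.
Finally, $x$ acts on $R_\UU$ as multiplication by $\bar a$, which gives the last claim.
\end{proof}

Call an operator on $\UU$ \emph{tame} if it preserves Li's filtration and induces multiplication by an element of $R_\UU$ on $\gr\UU$.
Call it \emph{small} if this element is nilpotent.
The operators $x^{\pm1}$ and $u_{(-n)}$, $n\ge1$, are tame and the latter are small if $u$ has negative weight.
Since $R_\UU$ is noetherian, its nilradical is nilpotent.
With \ref{L2}, this gives the following principle.
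\begin{enumerate}[label=(N)]
\item\label{N} For each $h$, there is a $t$ such that every product of tame operators, at least $t$ of which are small, takes values in weights greater than $h$.
\end{enumerate}

\begin{lemma}\label{lem:clear}
Let $f\in\UU_0$ be such that $\bar f-\bar a^k$ is nilpotent, for some $k\ge1$.
Then, each $u\in\UU$ satisfies $f_{(-1)}^nu\in\VV$ for all $n\gg0$.
\end{lemma}
\begin{proof}
Write $f_{(-1)}=x^k+y$, so that $y$ is small, and put $y_i=x^{-k(i+1)}yx^{ki}$.
Then,
\begin{equation}
x^{-kn}f_{(-1)}^nu=(1+y_{n-1})\cdots(1+y_0)u.
\end{equation}
The $y_i$ preserve weights and are small.
They span a finite-dimensional space of operators, by \eqref{eq:conj}.
By \ref{N}, the right-hand side therefore lies in a finite-dimensional subspace that does not depend on $n$.
For $n\gg0$, $x^{kn}$ maps this subspace into $\VV$.
\end{proof}

\subsection{A Darboux theorem}

Let $J^1,\dots,J^r$ be the basis of $\hh$ dual to $q^1,\dots,q^r$.
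We now correct the $a^i$ order by order.
The formula \eqref{eq:homotopy} below is a form of the usual homotopy for the variational complex, see \cite{BDK}.

\begin{proposition}\label{prop:darboux}
There exist $e^i\in\UU_0$, of charge $q^i$ and with $\bar e^i-\bar a^i$ nilpotent, such that
\begin{equation}
J^i_{(m)}e^j=0\quad\text{and}\quad e^i_{(n)}e^j=0,\qquad\text{for all}\ i,j\ \text{and all}\ m\ge1,\ n\ge0.
\end{equation}
\end{proposition}
\noindent Here and in Section~\ref{sec:split}, the superscripts on $e^i$ and $e^j$ are labels rather than powers.
\begin{proof}
\emph{A filtration.}
Order $\ZZ^2$ lexicographically and put $\eps=(0,1)$.
Assign degree $-\eps$ to $\hh$ and degree $(p,0)$ to $\UU_{-p}$, for $p\in\ZZ_{\ge0}$.
The sum of these spaces is closed under the products $u_{(n)}v$, $n\ge0$, and such a product has degree at least $\deg u+\deg v+\eps$.
Let $\FF^\tau$ be the span of the monomials $u^1_{(-n_1)}\cdots u^k_{(-n_k)}\wun$, $n_i\ge1$, in elements of these spaces with total degree at least $\tau$.
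Induction on the lengths of the monomials, using the commutator and iterate formulae, gives
\begin{equation}
\FF^\tau{}_{(n)}\FF^{\tau'}\subseteq\FF^{\tau+\tau'}\ \ (n<0)\qquad\text{and}\qquad\FF^\tau{}_{(n)}\FF^{\tau'}\subseteq\FF^{\tau+\tau'+\eps}\ \ (n\ge0).
\end{equation}
Hence, $P=\bigoplus_\tau P^\tau$, where $P^\tau=\FF^\tau/\FF^{\tau+\eps}$, is a Poisson vertex algebra whose brackets have degree $\eps$.
Note that $\FF^{(p,1)}=\bigcup_d\FF^{(p+1,-d)}$.
Moreover, \ref{N} shows that this space has no nonzero vectors of weight at most $0$ when $p\gg0$.

We use the same letters for vectors and their symbols in $P$.
Each $a^i$ is invertible in $P^{(0,0)}$, because $a_{(-1)}(x^{-1}\wun)=\wun$.
Define $c^i=\pd a^i/a^i$ and $\beta^i_n=-\pd^{(n)}(J^i/a^i)$ in $P$, with $\beta^i_n=0$ for $n<0$.
The only nonzero brackets between the generators of $P$ are those that record the charges.
Consequently,
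\begin{equation}\label{eq:canon}
a^i_{(l)}\beta^j_n=\delta_{ij}\delta_{ln},\qquad J^i_{(m)}\beta^j_n=-\delta_{ij}\beta^j_{n-m},\qquad J^i_{(m)}\pd^nc^j=m!\,\delta_{ij}\delta_{m,n+1},
\end{equation}
for $l,n\ge0$ and $m\ge1$.
Furthermore, the derivation $\sum_{k,n}\beta^k_na^k_{(n)}$ counts the number of currents in a monomial, so it acts on $P^{(p,-d)}$ as multiplication by $d$.

\emph{The induction.}
Consider the errors $\eta^{ij}_m=J^i_{(m)}a^j$, $m\ge1$, and $\omega^{ij}_n=a^i_{(n)}a^j$, $n\ge0$, in $\UU$.
Let $H(\tau)$ be the statement that all the $\eta^{ij}_m$ lie in $\FF^\tau$ and all the $\omega^{ij}_n$ lie in $\FF^{\tau+\eps}$.
The errors have negative weights, so $H(1,-1)$ holds.
Assuming $H(\tau)$ for $\tau=(p,-d)$, with $p\ge1$ and $d\ge0$, we shall arrange $H(\tau+\eps)$ by adding to each $a^j$ an element of $\FF^\tau$ of the same weight and charge.
Such a correction is nilpotent in $R_\UU$ and does not change the symbol of $a^j$.
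Since $H(p,1)$ implies $H(p+1,-d')$ for some $d'$, finitely many steps will make the errors vanish.

\emph{Correcting $\eta$.}
The $J^i_{(m)}$, $m\ge1$, are commuting derivations of $P$ that lower weights.
By \eqref{eq:canon}, $P$ is a polynomial ring in the $\pd^nc^j$ over their common kernel and they act as multiples of the partial derivatives.
As $J^k_{(n)}\eta^{ij}_m=J^i_{(m)}\eta^{kj}_n$, the Poincar\'e lemma gives $y^j\in P^\tau$ with $J^i_{(m)}y^j=\eta^{ij}_m$.
Subtract homogeneous lifts of the $y^j$ from the $a^j$.
The $\eta^{ij}_m$ and the $\omega^{ij}_n$ now all lie in $\FF^{\tau+\eps}$.

\emph{Correcting $\omega$.}
Take the symbols of the $\omega^{ij}_n$ in $P^{\tau+\eps}$ and define
\begin{equation}\label{eq:homotopy}
Y^j=\sum_{k,n}\beta^k_n\,\omega^{kj}_n\in P^\tau.
\end{equation}
The commutator formula gives $J^i_{(m)}\omega^{kj}_n=\delta_{ik}\omega^{kj}_{m+n}$ in $P$, because the terms involving $\eta$ lie in $\FF^{\tau+2\eps}$.
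With \eqref{eq:canon}, this shows that $J^i_{(m)}Y^j=0$ for $m\ge1$.

Now fix $i$, $j$ and $m\ge0$.
The commutator formula also gives
\begin{equation}
a^k_{(n)}\omega^{ij}_m-a^i_{(m)}\omega^{kj}_n=\sum_{l=0}^n\binom nl(\omega^{ki}_l)_{(m+n-l)}a^j.
\end{equation}
Call this element $K^k_n$.
Since $\omega^{ij}_m$ contains $d-1$ currents, we obtain
\begin{equation}\label{eq:half1}
a^i_{(m)}Y^j=\omega^{ij}_m+\sum_{k,n}\beta^k_n\bigl(a^k_{(n)}\omega^{ij}_m-K^k_n\bigr)=d\,\omega^{ij}_m-\sum_{k,n}\beta^k_nK^k_n.
\end{equation}
On the other hand, the Leibniz rule in the first argument reads
\begin{equation}
Y^i_{(m)}a^j=\sum_{k,l,s}\pd^{(s)}\omega^{ki}_l\cdot(\beta^k_l)_{(m+s)}a^j+\sum_{k,l,s}\pd^{(s)}\beta^k_l\cdot(\omega^{ki}_l)_{(m+s)}a^j.
\end{equation}
As $(\beta^k_l)_{(n)}a^j=(-1)^{l+1}\delta_{kj}\delta_{ln}$, the first sum is $\sum_s(-1)^{m+s+1}\pd^{(s)}\omega^{ji}_{m+s}$, which is $\omega^{ij}_m$ by skew-symmetry.
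As $\pd^{(s)}\beta^k_l=\binom{l+s}l\beta^k_{l+s}$, the second is $\sum_{k,n}\beta^k_nK^k_n$.
Adding \eqref{eq:half1}, we conclude that
\begin{equation}
a^i_{(m)}Y^j+Y^i_{(m)}a^j=(d+1)\,\omega^{ij}_m.
\end{equation}
Subtract homogeneous lifts of the $Y^j/(d+1)$ from the $a^j$.
This keeps the $\eta^{ij}_m$ in $\FF^{\tau+\eps}$ and moves the $\omega^{ij}_m$ into $\FF^{\tau+2\eps}$, the terms quadratic in $Y$ being in $\FF^{2\tau+\eps}\subseteq\FF^{\tau+2\eps}$.
This is $H(\tau+\eps)$.
\end{proof}

\subsection{Splitting off the half-lattice}\label{sec:split}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Let $\mathsf{C}\subseteq\UU$ be the commutant of $e^1,\dots,e^r$, in which these fields are central.
Each $\bar e^i$ is a unit of $R_\UU$, so $e^i_{(-1)}$ is bijective on $\UU$ by \ref{L1} and \ref{L2}, hence also on $\mathsf{C}$.
The $e^i$ thus have inverses in the centre of $\mathsf{C}$.

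Let $f$ be the product of the $e^i$.
By Lemma~\ref{lem:clear}, some positive power $e$ of $f$ belongs to $\VV$.
It commutes with itself and has weight $0$, so it is localisable.
It is also $\hh$-primary and not nilpotent.
Applying Lemma~\ref{lem:clear} to $e$ shows that $\UU=\Ve$.

We next decompose $\UU$.
Define fields of $\UU$ by
\begin{equation}
c^i=(e^i)^{-1}\pd e^i\quad\text{and}\quad d^i=J^i-\tfrac12\sum_j\kappa_{ij}c^j,\qquad\text{where}\ J^i_{(1)}J^j=\kappa_{ij}\wun.
\end{equation}
By Proposition~\ref{prop:darboux}, these form $r$ commuting copies of the Heisenberg pair of $\Pi$.
The winding numbers of $\UU$ are $0$, so $c^i_{(0)}=0$.
Since weights are bounded below, we have
\begin{equation}
\UU=\CC[c^i_{(-n)},d^i_{(-n)}]\otimes\Omega\qquad\text{and}\qquad\mathsf{C}=\CC[c^i_{(-n)}]\otimes\Omega,
\end{equation}
where $n\ge1$ and $\Omega=\bigoplus_{q\in\Lambda}\Omega_q$ is the space of Heisenberg primaries.
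The second equality holds because $\pd e^i=c^ie^i$ forces $e^i(z)u$ to be regular whenever $c^i(z)u$ is.

Let $\widetilde\WW$ be the quotient of $\mathsf{C}$ by the ideal generated by the $e^i-\wun$.
This ideal is the sum of the images of the $c^i_{(-n)}$ and the $e^i_{(-1)}-1$.
Thus, $\widetilde\WW$ is graded by the finite group $\Lambda/Q$, where $Q=\sum_i\ZZ q^i$, and the quotient map $v\mapsto[v]$ restricts to bijections $\Omega_q\to\widetilde\WW_{q+Q}$.

Put $c(q)=\sum_iq(J^i)c^i$ and let $\Pi_\Lambda$ be the half-lattice vertex algebra generated by the $c^i$, the $d^i$ and the $\ee^{c(q)}$, $q\in\Lambda$.
A basis of $\Lambda$ identifies it with $\Pi^{\otimes r}$.
Sending $v\in\Omega_q$ to $\ee^{c(q)}\otimes[v]$ defines an isomorphism of Heisenberg modules
\begin{equation}
\Phi\colon\UU\longrightarrow(\Pi_\Lambda\otimes\widetilde\WW)^{\widetilde\Gamma},\qquad\widetilde\Gamma=\operatorname{Hom}(\Lambda/Q,\CC^\times),
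\end{equation}
with $\widetilde\Gamma$ acting oppositely on the two factors.
For $v\in\Omega_q$ and $v'\in\Omega_{q'}$, the series $v(z)v'\in\mathsf{C}((z))$ is an eigenvector of each $d^i_{(n)}$, $n\ge1$, with eigenvalue $q(J^i)z^n$.
Hence,
\begin{equation}
v(z)v'=\exp\Bigl(\sum_{n\ge1}c(q)_{(-n)}\frac{z^n}n\Bigr)\theta(z)
\end{equation}
for some $\theta(z)\in\Omega_{q+q'}((z))$, and $[\theta(z)]=[v](z)[v']$.
The same exponential appears in $\ee^{c(q)}(z)\ee^{c(q')}$, so $\Phi$ respects products of primaries.
The Borcherds identity for the Heisenberg fields extends this to all products.

As $\UU$ is simple, $\widetilde\WW$ has no nonzero proper $\widetilde\Gamma$-stable ideal.
So if $I$ is a maximal ideal, then its translates have intersection $0$ and $\widetilde\WW$ is the product of the corresponding simple quotients.
In particular, it has finitely many ideals and these are homogeneous for the weight grading.
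Let $\WW=\widetilde\WW/I$ and let $\Gamma\subseteq\widetilde\Gamma$ be the stabiliser of $I$.
Projecting onto this factor turns $\Phi$ into \eqref{eq:main}.

Finally, $R_{\Pi_\Lambda}=\CC[\Lambda][d^1,\dots,d^r]$ has dimension $2r$.
Setting $\ee^{c(q)}=1$ and $d^i=0$ gives a surjection $R_\UU\to R_{\Pi_\Lambda}\otimes R_\WW\to R_\WW$, so $R_\WW$ is finitely generated.
The middle algebra is integral over its $\Gamma$-invariants, which form the image of $R_\UU$.
Lemma~\ref{lem:U} now gives $\dim X_\WW+2r\le\dim X_\UU\le\dim X_\VV$.
\end{proof}

\begin{remark}\label{rem:conf}
Suppose that $\VV$ has strong CFT type and that the new weights are nonnegative.
Then, no corrections are needed and the $e^i=a^i$ are primary for the conformal vector $L+\pd\xi$.
Choose the conformal vector of $\Pi_\Lambda$ that has the same operator products with $\hh$ and the $e^i$.
The difference of the two is then a conformal vector for $\WW$.
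\end{remark}

\section{Examples}\label{sec:ex}

We finish by making the standard modules explicit in the weight case and applying our results to W-algebras.

\subsection{Weight modules}

Let $\VV$ be simple of strong CFT type and take $\hh$, $e$, $\WW$ and $\Gamma$ as in Theorem~\ref{thm:exist}.
By a \emph{weight module}, we mean one on which the $J_{(0)}$, $J\in\hh$, are diagonalisable and the $J_{(n)}$, $n>0$, are locally nilpotent.
Relaxed highest-weight modules and their spectral flows are examples.
If $(\kappa_{ij})$ is nondegenerate, then so is every generalised weight module with finite-dimensional weight spaces \cite[Sec.~3.1]{AKR2}.

The weight modules of $\Pi^{\otimes r}$ are completely reducible, by the usual argument for lattice vertex algebras \cite{BDT}.
(The positive modes of the $c^i$ are automatically locally nilpotent.)
We denote the irreducibles by $\Pi^\ell_{[j]}$, where $\ell\in\ZZ^r$ is the vector of winding numbers and $[j]\in\CC^r/\ZZ^r$ is the coset of charges.
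Changing $\ell$ is spectral flow.

\begin{corollary}\label{cor:weight}
If $\Gamma$ is trivial, then every irreducible weight $\VV$-module is the socle of $\Pi^\ell_{[j]}\otimes\mathcal{E}$, for a unique choice of $\ell$, $[j]$ and irreducible $\WW$-module $\mathcal{E}$.
In general, it is the socle of a unique standard module that decomposes over $(\Pi^{\otimes r})^\Gamma\otimes\WW^\Gamma\cong\Pi^{\otimes r}\otimes\WW^\Gamma$ into at most $|\Gamma|$ irreducibles of this form.
\end{corollary}
\begin{proof}
Let $\NN=\MM[e_k^{-1}]$ be the standard module of Theorem~\ref{thm:complete}.
As $[J_{(n)},e_j]$ is a multiple of $e_{j-n}$ and the $e_j$ with $j<k$ are locally nilpotent, $\NN$ is again a weight module.
If $\Gamma$ is trivial, then complete reducibility gives the stated form.
In general, $(\Pi^{\otimes r})^\Gamma\otimes\WW^\Gamma$ consists of the vectors of $\Ve$ whose charges lie in a sublattice of $\Lambda$ of index $|\Gamma|$.
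Decompose $\NN$ according to the cosets of this sublattice.
Each nonzero summand is irreducible, because $\NN$ is spanned by the $v_{(n)}m$ for any nonzero $m\in\NN$.
\end{proof}

\subsection{Affine vertex operator algebras and W-algebras}

Let $\mathfrak{g}$ be a simple Lie algebra, $f\in\mathfrak{g}$ nilpotent and $k$ noncritical.
With its Dynkin grading, the simple W-algebra $\WW_k(\mathfrak{g},f)$ has strong CFT type \cite{KW,AvE}.
Our three main results therefore apply to it, in every type and at every such level, whenever a torus of the reductive centraliser of $f$ acts nontrivially on its associated variety.

For example, take $f=0$ and $k\notin\ZZ_{\ge0}$.
Then, $\mathsf{L}_k(\mathfrak{g})$ is not $C_2$-cofinite \cite{DM}.
Its associated variety is thus a nonzero invariant cone, which spans $\mathfrak{g}^*$.
We may therefore take $r=\operatorname{rank}\mathfrak{g}$.
No nonzero element of $\mathfrak{g}$ is nilpotent in the $C_2$-algebra, so Remark~\ref{rem:conf} applies as well.

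\subsection{Subregular W-algebras of type A}

We can also treat embeddings that are already known.
Let $\VV^k$ and $\WW^k$ be the universal subregular and principal W-algebras of $\mathfrak{sl}_n$, with $k\ne-n$, and let $\VV_k$ and $\WW_k$ be their simple quotients.
Fehily \cite{Feh1} constructed a conformal, charge-preserving embedding $\VV^k\hookrightarrow\Pi\otimes\WW^k$ that sends the generator $e=G^+$ to $\ee^c$.
He also showed that it descends to the simple quotients if and only if
\begin{equation}\label{eq:levels}
i(k+n-1)\notin\ZZ_{>0}\qquad\text{for all}\ i=1,\dots,n-1.
\end{equation}

\begin{corollary}\label{cor:subreg}
\leavevmode
\begin{enumerate}
\item Every irreducible $\VV^k$-module is the socle of a unique irreducible $(\Pi\otimes\WW^k)$-module if and only if \eqref{eq:levels} holds.
\item In this case, every irreducible $\VV_k$-module is the socle of a unique irreducible $(\Pi\otimes\WW_k)$-module.
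\item For every $k\ne-n$, $\VV^k$ is the kernel of a single screening operator on $\Pi\otimes\WW^k$.
\end{enumerate}
\end{corollary}
\begin{proof}
Regrade so that $G^+$ has weight $0$.
The other free generators of $\VV^k$ then have weights $1,2,\dots,n$, so $e$ is localisable.
By Proposition~\ref{prop:loc}, the embedding extends to an injective homomorphism $\VV^k[e^{-1}]\to\Pi\otimes\WW^k$.
It is an isomorphism because, in each charge, both sides have graded dimension
\begin{equation}
\prod_{i\ge1}(1-q^i)^{-2}\prod_{s=2}^n\prod_{i\ge s}(1-q^i)^{-1}.
\end{equation}
If $e$ is not nilpotent in $\VV_k$, then $\VV_k[e^{-1}]$ is a simple quotient of $\Pi\otimes\WW^k$, so it is $\Pi\otimes\WW_k$.
Hence, $e$ is not nilpotent in $\VV_k$ exactly when the embedding descends.
Now apply Theorem~\ref{thm:complete} and Corollary~\ref{cor:one}.
\end{proof}

\begin{remark}
For $n=3$, condition \eqref{eq:levels} reads $k\notin\frac12\ZZ_{\ge-3}$.
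Corollary~\ref{cor:subreg} thus extends the Bershadsky--Polyakov completeness theorem of \cite{AKR2} to all irreducible modules.
At nondegenerate admissible levels, $\Pi\otimes\WW_k$ has length $2$ over $\VV_k$, see \cite[Thm.~4.24]{FKR} and \cite[Sec.~4.1]{AKR2}.
The Bershadsky--Polyakov minimal model is then also the kernel of a single screening operator, by Corollary~\ref{cor:one}.
\end{remark}

\end{document}
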